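\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\fS}{\mathfrak S}
\newcommand{\WP}{\operatorname{WP}}
\newcommand{\Mob}{\operatorname{M\ddot ob}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\wt}{\widetilde}
\title{The Weil--Petersson group is the largest\\ Cameron--Martin group on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study arbitrary laws on circle homeomorphisms under composition with a
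fixed map \(a\). If two laws \(\mu_1,\mu_2\) are quasi-invariant under
M\"obius maps and \(a\) is not Weil--Petersson, we prove that \(a\mu_1\) and
\(\mu_2\) are mutually singular. No regularity is assumed of \(a\) or of the
samples. SLE weldings are known to be quasi-invariant under the whole
Weil--Petersson group. Hence a group containing the M\"obius maps admits a
quasi-invariant measure on \(\operatorname{Homeo}_+(S^1)\) if and only if it
consists of Weil--Petersson maps. For \(C^{1+\alpha}\) diffeomorphisms this
means \(\alpha>1/2\). We also bound the relative entropy of composition from
below by the Loewner energy, for every law and with an absolute constant,
after a M\"obius average and up to a cutoff at energy one. The singularity
theorem of S.~Fan for SLE weldings is a special case. The proof attaches to
any law a random point of the closed Siegel disc, and uses a bound on the
symplectic form of \(H^{1/2}\) that survives rough changes of variable.
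\end{abstract}

\noindent\textbf{MSC 2020:} 60B15, 60G30, 30F60, 30C62, 60J67, 28C10.\\
\noindent\textbf{Keywords:} quasi-invariance, Weil--Petersson class, Loewner
energy, relative entropy, Siegel disc, conformal welding.

\section{Introduction}

Let \(\sigma\) be a random element of \(X=\operatorname{Homeo}_+(S^1)\) with law
\(\mu\), and write \(a\mu\) for the law of \(a\circ\sigma\). The maps \(a\) for
which \(a\mu\) is equivalent to \(\mu\) form the \emph{Cameron--Martin group} of
\(\mu\). Its size says how closely \(\mu\) imitates the Haar measure that \(X\)
lacks. This paper determines how large that group can be. Among laws
that are quasi-invariant under the M\"obius group \(\Mob\), there is a largest
possible Cameron--Martin group, and it is the Weil--Petersson group.

The geometric background is as follows. The Weil--Petersson group \(\WP\)
consists of the absolutely continuous \(a\in X\) with \(\log a'\in H^{1/2}\)
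\cite{Shen}. Its quotient by \(\Mob\) is a K\"ahler manifold \cite{TT}, and the
Loewner energy \(I^L\) is a multiple of a K\"ahler potential \cite{Wang}. We
set \(I^L=\infty\) outside \(\WP\).

This geometry has recently been found in the welding law \(P_\kappa\) of the
SLE\(_\kappa\) loop, \(0<\kappa\le4\). The law \(P_\kappa\) is quasi-invariant
under \(\WP\), by Fan and Sung \cite{FS} for \(\kappa<4\) and by \cite{CHY,Fan}
including \(\kappa=4\). Cho, Healey and Yum \cite{CHY} showed that
\(\Ent(aP_\kappa|P_\kappa)\) is a multiple of \(I^L(a)\) plus a capacity term.
Fan \cite{Fan} showed that \(aP_\kappa\perp P_\kappa\) for \(a\notin\WP\). These
results leave open why this particular class appears, and whether another law
could do better. Our first theorem shows that the class is imposed by the
circle, whatever the law.

Let \(\chi\) be normalized Haar measure on
\(Q=\{g\in\Mob:|g(0)|\le\frac12\}\), and put \(\mu^\flat=\int g\mu\,d\chi(g)\).
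The \emph{overlap} of two probability measures is the mass of their minimum.

\begin{theorem}[Universal singularity]\label{thm:A}
Let \(\mu_1,\mu_2\) be \(\sigma\)-finite Borel measures on \(X\), each
quasi-invariant under \(\Mob\). Then
\[
 a\mu_1\perp\mu_2\qquad\text{for every }a\in X\setminus\WP .
\]
More precisely, there is a function \(\Phi:(0,1]\to(0,\infty)\) with the
following property. If \(\mu_1,\mu_2\) are any probability measures on \(X\),
\(a\in X\), and \(a\mu_1^\flat\) and \(\mu_2^\flat\) have overlap at least
\(\varrho\), then \(I^L(a)\le\Phi(\varrho)\). Both statements also hold with \(X\)
replaced, as sample space, by the space \(\cD\) of dense sequences of distinct
points of the circle.
\end{theorem}

The samples need not be weldings, and \(a\) need not be quasisymmetric.
Nothing comparable holds for translations of a Hilbert space: a trace-class
covariance stays trace class after multiplication by a suitable unbounded
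factor, so no Cameron--Martin space is maximal.

The second theorem is the part of the entropy identity of \cite{CHY} that
holds for all laws.

\begin{theorem}[Entropy--energy inequality]\label{thm:B}
There is an absolute constant \(c>0\) such that, for every probability measure
\(\mu\) on \(X\) and every \(a\in X\),
\[
 \int_Q\Ent\bigl((g^{-1}ag)\mu\,\big|\,\mu\bigr)\,d\chi(g)\ \ge\ c\,\min\{1,I^L(a)\}.
\]
The left side tends to infinity with \(I^L(a)\), uniformly in \(\mu\).
\end{theorem}

For \(\mu=P_\kappa\) and \(a\) on the flow of \(\cos2\theta\,\partial_\theta\) near
the identity, the two sides have the same order by \cite{CHY}. So the power
of \(I^L\) cannot be improved.

\begin{corollary}\label{cor:C}
\begin{enumerate}
\item Let \(G\) be a group with \(\Mob\subset G\subset X\). There is a nonzero
\(\sigma\)-finite \(G\)-quasi-invariant measure on \(X\) if and only if
\(G\subset\WP\). The same holds on the space of fully supported probability
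measures on the circle.
\item For the \(C^{1+\alpha}\) diffeomorphisms, \(0<\alpha<1\), such a measure
exists if and only if \(\alpha>\frac12\). There is none for the \(C^1\),
bi-Lipschitz or quasisymmetric maps.
\item If \(\sigma\sim P_\kappa\), \(a\notin\WP\) and \(b\in X\), then the law of
\(a\circ\sigma\circ b\) is singular to \(P_{\kappa'}\), for all
\(\kappa,\kappa'\in(0,4]\).
\item If \(a\in X\) and \(a\Mob a^{-1}\subset\WP\), then \(a\in\WP\).
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{thm:A} has three steps. We first interpolate
\(n\) values of the sample linearly and take the period (Grunsky) matrix \(Z_n\)
of the result. It is a contraction, so its law has limit points however
rough the sample is. On the overlap, the limits \(Z\) and \(\wt Z\) taken before
and after applying \(a\) are orthogonal for the symplectic form of \(H^{1/2}\)
twisted by \(a\). That form is unbounded unless \(a\) is quasisymmetric, but it
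is bounded in mean on stationary random functions (Lemma~\ref{lem:pair}).
Next we use that rotations act on \(Z\) with positive frequencies only.
Combined with the orthogonality, this forces \(a\) to be quasisymmetric.
Finally, M\"obius averaging makes linear statistics of \(\wt Z\) small, while
Jensen's inequality makes one of them large unless \(a\in\WP\).

The closest earlier result is \cite[Theorem~1.4(ii)]{Fan}, which is
Corollary~\ref{cor:C}(iii) for \(\kappa=\kappa'\), together with its image under
inversion. Its proof uses multiplicative chaos estimates specific to
\(P_\kappa\). Part (iv) contains Fan's theorem that \(\WP\) is its own normalizer.
For the log-correlated Gaussian field and its chaos, the necessity of
\(\WP\) was derived in \cite{FS} from the Feldman--H\'ajek theorem. Earlier
measures quasi-invariant under smoother diffeomorphisms are due to
Shavgulidze \cite{Sha} and to Malliavin and Malliavin \cite{MM}. We know of no
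earlier result that identifies the obstruction for general laws.

Several ideas below are borrowed. Viewing a rotation orbit as the boundary
of a holomorphic disc through the round circle is the mean-value argument of
\cite{CHY}. The action on the Siegel disc is that of Nag and Sullivan
\cite{NS}. Approximating a homeomorphism by welding at finitely many points
goes back at least to Bishop \cite{Bishop}. Lemma~\ref{lem:mob} is a local
form of the orthogonality relations for the affine group \cite{DM}. Proving
quasisymmetry before the Weil--Petersson property follows the order of
\cite{Fan}.

\begin{remark}[Scope]
Theorem~\ref{thm:A} is an upper bound: a given law may have a much smaller
Cameron--Martin group than \(\WP\). The two theorems use no result on SLE.
The corollary uses the quasi-invariance of \(P_\kappa\) under \(\WP\), quoted
from the preprints \cite[Corollary~4.12]{FS} and \cite[Theorem~1.1]{CHY}.
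\end{remark}

Section~\ref{sec:siegel} recalls the Siegel disc, and Section~\ref{sec:pair}
introduces the twisted pairing. The three steps occupy
Sections~\ref{sec:limit}--\ref{sec:WP}. Section~\ref{sec:ent} proves
Theorem~\ref{thm:B} and the corollary, and Section~\ref{sec:open} lists open
questions. Two deterministic lemmas are proved in the appendices.

\section{The Siegel disc and its symmetries}\label{sec:siegel}

We write the circle as \(\T=\mathbb R/2\pi\mathbb Z\), identify homeomorphisms
with their lifts, and put \(R_\theta(t)=t+\theta\). The letter \(C\) denotes
absolute constants. We write \(\E\) for the integral against a measure of mass
at most one.

Let \(\cH\) be complex \(H^{1/2}(\T)\) modulo constants, with orthonormal basis
\(e_k=|k|^{-1/2}e^{ik\theta}\), \(k\ne0\). We write \(y=(p,q)\) for
\(\sum_{k\ge1}(p_ke_k+q_ke_{-k})\), and \(\cH_-=\{p=0\}\). The bilinear form
\(\omega(y,z)=\frac1{2\pi i}\int_\T z\,dy\) satisfies
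\[
 p_k=\omega(y,e_{-k}),\qquad q_k=-\omega(y,e_k),\qquad
 \omega(y,\bar y)=\|p\|^2-\|q\|^2 .
\]
The closed Siegel disc \(\fS\) is the set of symmetric matrices
\(Z=(Z_{jk})_{j,k\ge1}\) of operator norm at most one. It is compact and
metrizable for entrywise convergence. Put
\[
 W_Z=\{(Zq,q):q\in\ell^2\},\qquad y_j(Z)=e_{-j}+\sum_kZ_{kj}e_k\in W_Z .
\]
The space \(W_Z\) is its own \(\omega\)-orthogonal. For \(K\) of finite rank we
write \(\langle Z,K\rangle=\operatorname{tr}(K^*Z)\). The Hilbert--Schmidt
norm is \(\|K\|_2\).

We use two published facts.
\begin{itemize}
\item[(F1)] The map \(T_ay=y\circ a^{-1}\) is bounded on \(\cH\) if and only if
\(a\) is quasisymmetric. It is then invertible and preserves \(\omega\)
\cite{BA}, \cite[Theorem~3.1]{NS}.
\end{itemize}
For such \(a\) write
\(T_a=\bigl(\begin{smallmatrix}A&B\\ \bar B&\bar A\end{smallmatrix}\bigr)\).
Preservation of \(\omega\) says that
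\(T_a^{-1}=\bigl(\begin{smallmatrix}A^*&-B^{\mathsf T}\\-B^*&A^{\mathsf T}\end{smallmatrix}\bigr)\).
In particular \(A\) is invertible. Put \(V=\bar A^{-1}\), \(Z(a)=BV\) and
\(\Gamma=V\bar B\).
\begin{itemize}
\item[(F2)] A quasisymmetric \(a\) lies in \(\WP\) if and only if \(Z(a)\) is
Hilbert--Schmidt. In that case \(I^L(a)=-12\log\det(1-Z(a)^*Z(a))\)
\cite{TT,HS,Wang}.
\end{itemize}

The block relations give \(Z(a)^*Z(a)=1-V^*V\) and \(\Gamma\Gamma^*=1-VV^*\).
So \(Z(a)\) and \(\Gamma\) have the same approximation numbers
\(r=s_1\ge s_2\ge\cdots\), and
\begin{equation}\label{eq:r}
 \|V\|\le1,\qquad 1-r^2=\|A\|^{-2}\ge\|T_a^{-1}\|^{-2}.
\end{equation}
They also give \(T_aW_Z=W_{a\cdot Z}\), where
\begin{equation}\label{eq:act}
 a\cdot Z=(AZ+B)(\bar BZ+\bar A)^{-1}=Z(a)+V^{\mathsf T}Z(1+\Gamma Z)^{-1}V .
\end{equation}
In particular \(Z(a\circ b)=a\cdot Z(b)\). For M\"obius maps \(B=0\) and \(A\)
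is unitary. For \(|\zeta|\le1\) put \((Z_\zeta)_{jk}=\zeta^{j+k}Z_{jk}\); then
\(R_\theta\cdot Z=Z_{e^{-i\theta}}\).

\begin{lemma}[Jensen]\label{lem:jensen}
Let \(\nu\) be a rotation-invariant probability on \(\fS\) and \(F\) a bounded
Borel function. Suppose that each \(\zeta\mapsto F(Z_\zeta)\) is continuous on
the closed disc, holomorphic inside, and equal to \(1\) at \(0\). Then \(\E F=1\)
and \(\nu(|F|<\delta)\le\E|F|/\log(1/\delta)\) for \(0<\delta<1\).
\end{lemma}
\begin{proof}
On each rotation orbit \(F\) has mean \(1\), and \(\log|F|\) has nonnegative mean.
Hence \(\E\log^-|F|\le\E\log^+|F|\le\E|F|\).
\end{proof}

By \eqref{eq:act}, the function \(Z\mapsto\langle a\cdot Z,K\rangle\) has this
regularity, with value \(\langle Z(a),K\rangle\) at \(\zeta=0\). The next lemma
is the only place where M\"obius maps other than rotations are needed. It is
proved in Appendix~\ref{app:mob}.

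\begin{lemma}[M\"obius average]\label{lem:mob}
For \(Z\in\fS\) and \(K\) of finite rank,
\(\int_Q|\langle g\cdot Z,K\rangle|^2d\chi(g)\le C\|K\|_2^2\).
\end{lemma}

\section{The symplectic form across a rough change of variable}\label{sec:pair}

Call \(\varphi\in X\) \emph{nonsingular} if \(\varphi\) and \(\varphi^{-1}\) are
absolutely continuous. For \(y,\wt y\in\cH\) let \(U,\wt U\) be the periodic
harmonic extensions to the upper half-plane, bounded at \(i\infty\). Put
\[
 w(s,t)=\tfrac12(s+t)+\tfrac i2|t-s|,\qquad u(s,t)=U(w(s,t)),\qquad
 \wt u(s,t)=\wt U(w(\varphi(s),\varphi(t))).
\]
For nonsingular \(\varphi\) define, whenever the integral converges absolutely,
\begin{equation}\label{eq:def}
 \omega_\varphi(\wt y,y)=\frac1{2\pi i}\int_0^{2\pi}\!\!\int_s^\infty
 (\partial_su\,\partial_t\wt u-\partial_tu\,\partial_s\wt u)\,dt\,ds .
\end{equation}
For trigonometric polynomials this equals \(\omega(\wt y\circ\varphi,y)\), by
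Stokes' formula. The integrand is at most
\begin{equation}\label{eq:plus}
 |\nabla U|\,|\nabla\wt U|\,\bigl(\varphi'(s)+\varphi'(t)\bigr),
\end{equation}
the gradients being evaluated at \(w(s,t)\) and \(w(\varphi(s),\varphi(t))\).
If \(U,\wt U\) are both holomorphic, or both antiholomorphic, the integrand
equals \(\frac12U_x\wt U_x(\varphi'(t)-\varphi'(s))\). In that case it is at most
\begin{equation}\label{eq:minus}
 |\nabla U|\,|\nabla\wt U|\,\bigl|\varphi'(t)-\varphi'(s)\bigr| .
\end{equation}

To estimate such integrals, associate with a periodic function \(G\ge0\) on the
half-plane the square function
\[
 \cS_G(s)^2=\sum_{k\in\mathbb Z}2^k\sup\{G(w(s,t))^2:2^k\le|t-s|<2^{k+1}\}.
\]

\begin{lemma}[Weighted bilinear estimate]\label{lem:det}
Let \(\lambda(s,t)\) be the slope of \(\varphi\) between \(s\) and \(t\). Suppose
that periodic functions \(M,\wt M\) satisfy
\begin{equation}\label{eq:slope}
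 \max\{\lambda(s,t),\lambda(s,t)^{-1}\}\le3M(s)\wt M(\varphi(t))\qquad(s\ne t).
\end{equation}
Then, for periodic \(f,\wt f,G,\wt G\ge0\),
\begin{multline*}
 \int_0^{2\pi}\!\!\int_{\mathbb R}f(s)\wt f(\varphi(t))\,G(w(s,t))\,
 \wt G(w(\varphi(s),\varphi(t)))\,\varphi'(t)\,dt\,ds\\
 \le C\Bigl(\int_\T f^2M^{1/2}\cS_G^2\Bigr)^{1/2}
 \Bigl(\int_\T\wt f^2\wt M^{1/2}\cS_{\wt G}^2\Bigr)^{1/2}.
\end{multline*}
Moreover, for harmonic \(U\),
\(\cS_{|\nabla U|}(s)^2\le C\iint_{|x-s|\le3h}|\nabla U(x+ih)|^2\,dx\,dh/h\).
\end{lemma}

The proof is in Appendix~\ref{app:det}. The lemma applies to
\eqref{eq:plus}, because integrating a symmetric function over \(s<t\) against
\(\varphi'(s)+\varphi'(t)\) is the same as integrating it over all \(t\) against
\(\varphi'(t)\).

Let \(M_a(t)\ge1\) be the supremum of the slopes of \(a\) over intervals
containing \(t\). The Hardy--Littlewood inequality gives
\(|\{t\in\T:M_a(t)>\Lambda\}|\le C/\Lambda\). Hence
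\begin{equation}\label{eq:HL}
 \int_BM_a^{1/2}\le C|B|^{1/2}\qquad(B\subset\T).
\end{equation}
Condition \eqref{eq:slope} always holds with \(M=M_\varphi\) and
\(\wt M=M_{\varphi^{-1}}\).

For a random \(y\in\cH\) define the norm
\[
 N(y)^2=\int_0^\infty\sup_s\E|\nabla U(s+ih)|^2\,dh .
\]
We have \(\E\|y\|^2\le N(y)^2\), with equality if \(\E|\nabla U(s+ih)|^2\) does
not depend on \(s\). Equality holds in particular if the Fourier coefficients
of \(y\) are orthogonal in \(L^2\). For example, \(N(y_j(Z))^2\le2\) when the law
of \(Z\) is dominated by a rotation-invariant probability. By
Lemma~\ref{lem:det},
\begin{equation}\label{eq:SN}
 \int_\T\cS_{|\nabla U|}^2\le C\|y\|^2,\qquad
 \E\,\cS_{|\nabla U|}(s)^2\le CN(y)^2\quad\text{for every }s .
\end{equation}
If \(N(y)<\infty\), the Fej\'er means of \(y\) converge to \(y\) in the norm \(N\).
Indeed, for fixed \(h\) the map \(s\mapsto\nabla U(s+ih)\) is continuous into
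\(L^2\), and dominated convergence applies in \(h\).

\begin{lemma}[Boundedness in mean]\label{lem:pair}
Let \(a\) be nonsingular, and let \(y,\wt y\) be random elements of \(\cH\) with
finite norm \(N\), coupled in any way. Then the integral \eqref{eq:def} for
\(\omega_a(\wt y,y)\) is absolutely convergent in mean, and
\[
 \E|\omega_a(\wt y,y)|\le C\,N(\wt y)N(y),
\]
with \(C\) independent of \(a\). If \(y,\wt y\) are Lipschitz, or if \(a\) is
quasisymmetric, then \(\omega_a(\wt y,y)=\omega(\wt y\circ a,y)\) almost surely.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:det} to \eqref{eq:plus}, take expectations with the
Cauchy--Schwarz inequality, and use \eqref{eq:HL} and \eqref{eq:SN}. For the
last statement pass to the limit along Fej\'er means. In the Lipschitz case
they converge uniformly with bounded variation, so the Stieltjes integrals
converge. In the quasisymmetric case use (F1).
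\end{proof}

\section{The period matrix of an arbitrary law}\label{sec:limit}

Evaluation on a fixed dense sequence is an equivariant Borel map
\(X\to\cD\). It can only increase overlaps and decrease relative entropies.
We therefore work on \(\cD\), with the coordinatewise action.

For \(x\in\cD\) and \(n\ge2\), list \(x_1,\dots,x_n\) in cyclic order, starting
from \(x_1\). Let \(\sigma_{n,x}\in X\) send the grid points \(2\pi i/n\),
\(0\le i<n\), to these points and be affine on the cells between them. Put
\[
 Z_n(x)=Z(\sigma_{n,x})\in\fS .
\]
This is a Borel function of \(x\), since the matrix entries of
\(T_{\sigma_{n,x}}\) are continuous in \(x\). It satisfies
\(Z_n(R_\theta x)=R_\theta\cdot Z_n(x)\). For quasisymmetric \(\sigma\) and
\(y=(Z(\sigma)q,q)\), we will use that
\begin{equation}\label{eq:Y}
 y\circ\sigma\in\cH_-,\qquad\|y\circ\sigma\|^2=-\omega(y,\bar y)\le\|q\|^2 .
\end{equation}

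\begin{lemma}\label{lem:nu}
Let \(\mu\) be a probability on \(\cD\). Every weak limit point \(\nu\) of the
laws of \(Z_n\) under \(\mu^\flat\) is rotation invariant and satisfies
\begin{equation}\label{eq:L2}
 \int|\langle Z,K\rangle|^2d\nu\le C\|K\|_2^2\qquad(K\text{ of finite rank}).
\end{equation}
\end{lemma}
\begin{proof}
The measure \(\mu^\flat\) is rotation invariant, hence so is \(\nu\). Fix
\(g\in\Mob\) and \(x\), and put
\(\varphi=\sigma_{n,gx}^{-1}\circ g\circ\sigma_{n,x}\). Then \(\varphi'\to1\)
uniformly as \(n\to\infty\). Let \(y=((g\cdot Z_n(x))q,q)\) and
\(\wt y=(Z_n(gx)\wt q,\wt q)\). Put \(Y=y\circ g\circ\sigma_{n,x}\) and
\(\wt Y=\wt y\circ\sigma_{n,gx}\). By \eqref{eq:Y}, \eqref{eq:minus} and the
Cauchy--Schwarz inequality, for large \(n\),
\[
 \bigl|q^{\mathsf T}\bigl(Z_n(gx)-g\cdot Z_n(x)\bigr)\wt q\bigr|
 =|\omega(\wt y,y)|=|\omega(\wt Y\circ\varphi,Y)|
 \le C\|\varphi'-1\|_\infty\|q\|\|\wt q\| .
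\]
So \(\|Z_n(gx)-g\cdot Z_n(x)\|\to0\). Now \eqref{eq:L2} follows from
Lemma~\ref{lem:mob} by dominated convergence.
\end{proof}

Call a measure \(\pi\) on \(\fS\times\fS\) a \emph{stationary coupling} if each
marginal is dominated by a rotation-invariant probability. We write
\((Z,\wt Z)\) for the two coordinates.

\begin{proposition}[Orthogonality]\label{prop:R}
Let \(a\) be nonsingular and let \(\mu_1,\mu_2\) be rotation-invariant
probabilities on \(\cD\). Let \(\beta\) be a measure with \(\beta\le\mu_1\) and
\(a\beta\le\mu_2\). Let \(\pi_n\) be the image of \(\beta\) under
\(x\mapsto(Z_n(x),Z_n(ax))\). Then every weak limit point \(\pi\) of \((\pi_n)\)
is a stationary coupling, and
\begin{equation}\tag{R}\label{eq:R}
 \omega_a\bigl(y_k(\wt Z),y_j(Z)\bigr)=0\qquad\pi\text{-almost everywhere, for all }j,k\ge1 .
\end{equation}
\end{proposition}

\begin{proof}
Along a further subsequence the laws of \(Z_n\) under \(\mu_1\) and \(\mu_2\)
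converge. Their limits dominate the marginals of \(\pi\). Fix \(j\) and \(k\).

\emph{Step 1 (transfer to the grid).} Write \(\sigma=\sigma_{n,x}\) and
\(\wt\sigma=\sigma_{n,ax}\). Let \(Y\) be the partial Fourier sum of
\(y_j(Z_n(x))\circ\sigma\) of least order for which
\(\|Y\circ\sigma^{-1}-y_j(Z_n(x))\|\le1/n\). Define \(\wt Y\) in the same way
from \(k\) and \(ax\). By \eqref{eq:Y}, \(Y\) and \(\wt Y\) lie in the unit ball of
\(\cH_-\). Rotating \(x\) multiplies \(Y\) by a phase, and translates
\(Y\circ\sigma^{-1}\) and \(y_j(Z_n(x))\) up to the same phase. So their
difference has norm \(N\) at most \(1/n\) under \(\mu_1\). The same holds for
\(\wt Y\) under \(\mu_2\). Put \(\varphi=\wt\sigma^{-1}\circ a\circ\sigma\).
Lemma~\ref{lem:pair} and the change of variable \(\sigma\) in a Stieltjes
integral give
\begin{equation}\label{eq:step1}
 \int\bigl|\omega_a(y_k(\wt Z),y_j(Z))\bigr|\,d\pi_n
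 \le\int|\omega_\varphi(\wt Y,Y)|\,d\beta+C/n .
\end{equation}

\emph{Step 2 (slopes).} The map \(\varphi\) fixes the grid points. On a
subinterval \(J\) of a cell \(I\), its slope is the slope of \(a\) on
\(\sigma(J)\) divided by the slope of \(a\) on \(\sigma(I)\). Let \(M(s)\) be the
maximum of \(M_a\circ\sigma\) over \(s\) and the grid points within five cell
lengths of \(s\). Define \(\wt M\) likewise from \(M_{a^{-1}}\circ\wt\sigma\).

We claim that \eqref{eq:slope} holds. If \(|t-s|\) is at least three cell
lengths, the slope lies in \([\frac13,\frac53]\). Otherwise cut the interval at
the grid points. Each piece has an endpoint that is \(s\) or a grid point, and
an endpoint that is \(t\) or a grid point. So the slope of \(\varphi\) on each
piece and its inverse are at most \(M(s)\wt M(\varphi(t))\). The slope between
\(s\) and \(t\) is an average of these slopes, which proves the claim.

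\emph{Step 3 (cancellation on the grid).} Fix \(0<\delta<1\) and put
\(B=\{|\varphi'-1|>\delta/4\}\). Then
\begin{equation}\label{eq:split}
 |\varphi'(t)-\varphi'(s)|\le
 \bigl(\delta+\mathbf 1_B(s)+\mathbf 1_{\varphi(B)}(\varphi(t))\bigr)
 \bigl(\varphi'(s)+\varphi'(t)\bigr).
\end{equation}
Insert this in \eqref{eq:minus} and apply Lemma~\ref{lem:det} to the three
terms. In each resulting product, regard the first factor as a function of
\(x\) and the second as a function of \(ax\). After the Cauchy--Schwarz
inequality we may integrate them against \(\mu_1\) and \(\mu_2\) respectively.

Consider the first factor, and replace \(x\) by \(R_\theta x\) with \(\theta\)
uniform. The square function of \(Y\) does not change, and its square has
integral at most \(C\). For fixed \(s\), the point \(\sigma(s)\) and the images of
the grid points become uniformly distributed. Hence
\(\mathbb P_\theta(M(s)>\Lambda)\le C/\Lambda\), and so
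\[
 \E_\theta\,M(s)^{1/2}\le C,\qquad
 \E_\theta\bigl[\mathbf 1_B(s)M(s)^{1/2}\bigr]\le C\,\mathbb P_\theta(s\in B)^{1/2}.
\]
Now \(\varphi'(s)\) is \(a'(\sigma(s))\) divided by the slope of \(a\) on an
interval containing \(\sigma(s)\). That interval is no longer than the largest
gap between \(x_1,\dots,x_n\), which tends to zero. Since \(a\) has a finite
positive derivative almost everywhere, \(\sup_s\mathbb P_\theta(s\in B)\to0\)
for each \(x\). The second factor is treated in the same way, with \(a^{-1}\)
and \(\varphi^{-1}\). By dominated convergence, the right side of
\eqref{eq:step1} has upper limit at most \(C\delta\). It therefore tends to zero.

\emph{Step 4 (weak limit).} Let \(\omega^\varepsilon\) be the integral
\eqref{eq:def} for \(\omega_a(y_k(\wt Z),y_j(Z))\), restricted to
\(t-s\ge\varepsilon\). On this region both heights are bounded below, and the
gradients decay exponentially, uniformly in \((Z,\wt Z)\). So
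\(\omega^\varepsilon\) is continuous on \(\fS\times\fS\).

We claim that the part with \(t-s<\varepsilon\) tends to zero in mean as
\(\varepsilon\to0\), uniformly over all stationary couplings. Split \(y_j(Z)\)
into \(e_{-j}\) and its holomorphic part, and likewise \(y_k(\wt Z)\). In a term
containing \(e_{-j}\), apply Lemma~\ref{lem:det} with \(G\) cut off at height
\(\varepsilon\). Then \(\cS_G^2\le Cj\varepsilon\), and the term is small by
\eqref{eq:HL} and \eqref{eq:SN}. Terms containing \(e_{-k}\) are small for the
same reason, since \(a\) is uniformly continuous.

For the remaining term use \eqref{eq:minus}. By Lusin's theorem, \(a'\) is
continuous and positive on a compact set whose complement \(B\) satisfies
\(|B|+|a(B)|\le\delta^4\). For small \(\varepsilon\), \eqref{eq:split} then holds
with \(\varphi=a\) on \(t-s<\varepsilon\). Lemma~\ref{lem:det}, \eqref{eq:HL} and
\eqref{eq:SN} bound the term in mean by \(C\delta\). This proves the claim.

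It follows that \(\int|\omega_a(y_k(\wt Z),y_j(Z))|\,d\pi\) is the limit of the
left side of \eqref{eq:step1} along the subsequence. That limit is zero.
\end{proof}

\section{Orthogonality forces quasisymmetry}\label{sec:qs}

\begin{proposition}\label{prop:qs}
Let \(a\) be nonsingular, and let \(\pi\) be a stationary coupling of mass
\(\varrho>0\) satisfying \eqref{eq:R}. Then \(a\) is quasisymmetric,
\(\|T_a^{-1}\|\) is bounded by a decreasing function of \(\varrho\), and
\(\wt Z=a\cdot Z\) \(\pi\)-almost everywhere.
\end{proposition}

Let \(\nu_1,\nu_2\) be rotation-invariant probabilities dominating the
marginals. In this section \(\E\) and \(N\) refer to \(\nu_1\). Let \(\Pi_n\) be
the orthogonal projection of \(L^2(\nu_1)\) onto the functions of
\emph{frequency} \(n\), meaning \(f(Z_\zeta)=\zeta^nf(Z)\) for \(|\zeta|=1\). The
entry \(Z_{jk}\) has frequency \(j+k\). The projections \(\Pi_n\), and their sums
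\(\Pi_{\le0}\) and \(\Pi_{<0}\), also act on \(\cH\)-valued functions and do not
increase \(N\).

For \(\xi:\fS\to\cH\) with \(N(\xi)<\infty\) put
\[
 p_k=\omega_a(\xi,e_{-k}),\qquad q_k=-\omega_a(\xi,e_k).
\]
These stand in for the Fourier coefficients of \(\xi\circ a\), which need not
lie in \(\cH\). They belong to \(L^2(\nu_1)\), by Lemma~\ref{lem:pair} applied to
\(y=fe_{\pm k}\). We group them by their frequency under simultaneous rotation
of \(Z\) and of the circle:
\[
 p^m=(\Pi_{m+k}p_k)_{k\ge1},\qquad q^m=(\Pi_{m-k}q_k)_{k\ge1},\qquad
 \Omega_m(\xi)=\E\|p^m\|^2-\E\|q^m\|^2 .
\]

\begin{lemma}[Area formula]\label{lem:area}
We have \(\E\|p^m\|^2+\E\|q^m\|^2\le CN(\xi)^2\) for every \(m\in\mathbb Z\), and
\[
 \lim_{L\to\infty}\sum_{|m|<L}\Bigl(1-\frac{|m|}L\Bigr)\Omega_m(\xi)=\E\,\omega(\xi,\bar\xi).
\]
\end{lemma}
\begin{proof}
Take finitely many \(f_k\) of frequency \(m-k\). The function
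\(y=\sum\bar f_ke_k\) has orthogonal coefficients, so
\(N(y)^2=\sum\E|f_k|^2\). Lemma~\ref{lem:pair} gives
\(|\sum\E\bar f_kq_k|\le CN(\xi)N(y)\). This bounds \(q^m\), and \(p^m\) is
similar. So each \(\Omega_m\) is a quadratic form continuous for \(N\).

Now let \(\xi\) be a trigonometric polynomial whose coefficients have finitely
many frequencies. Such \(\xi\) are dense for \(N\), by Fej\'er summation in both
variables. Put \(\xi^t(Z)=\xi(Z_{e^{it}})\) and
\[
 \Psi(t)=\E\,\omega(\xi^t\circ a\circ R_{-t},\,\bar\xi\circ a).
\]
Since \(\xi\circ a\) is absolutely continuous, \(\Psi\) is continuous. Its
Fourier coefficient at \(e^{imt}\) is \(\Omega_m(\xi)\), and
\(\Psi(0)=\E\,\omega(\xi,\bar\xi)\). Fej\'er's theorem gives the formula for
these \(\xi\).

Changing variables, \(\Psi(t)=\E\,\omega_{a_t}(\xi^t,\bar\xi)\) with the
nonsingular map \(a_t=a\circ R_{-t}\circ a^{-1}\). Lemma~\ref{lem:pair} gives
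\(|\Psi(t)|\le CN(\xi)^2\). So the Fej\'er sums are quadratic forms bounded
uniformly in \(L\), and the formula extends to all \(\xi\) by density.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:qs}]
Fix a finitely supported \(u\in\ell^2\). Define \(\xi\in L^2(\nu_1;\cH)\) by
\[
 \E[f\xi]=\int f(Z)\,(\wt Zu,u)\,d\pi\qquad(f\text{ bounded}).
\]
Thus \(\xi\) is a conditional expectation given \(Z\), multiplied by a density
at most one. Hence \(N(\xi)<\infty\) and \(\E\|\xi\|^2\le2\|u\|^2\). By
\eqref{eq:R} and Fubini's theorem,
\begin{equation}\label{eq:Rxi}
 \E\,\omega_a\bigl(\xi,\bar f\,y_j(Z)\bigr)=0\qquad(f\text{ bounded},\ j\ge1).
\end{equation}

\emph{Step 1 (contraction in each frequency).} Take \(f\) of frequency \(m+j\) in
\eqref{eq:Rxi}. The coefficients of \(\bar fy_j(Z)\) are then orthogonal, so its
Fourier series converges in the norm \(N\). Therefore
\[
 \E[\bar fp_j]=\sum_k\E[\bar fZ_{kj}q_k]=\sum_k\E[\bar fZ_{kj}\,\Pi_{m-k}q_k].
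\]
This says that \(p^m=Zq^m\). In particular \(\E\|p^m\|^2\le\E\|q^m\|^2\).

\emph{Step 2 (the zero frequency).} The projections commute with
\(\omega_a(\cdot,e_k)\). With indices \(j,k\ge1\), this gives
\[
 \Omega_m(\Pi_{\le0}\xi)=\sum_{j\le-m}\E|p^m_j|^2-\sum_{k\ge m}\E|q^m_k|^2,\qquad
 \Omega_m(\Pi_{<0}\xi)=\sum_{j<-m}\E|p^m_j|^2-\sum_{k>m}\E|q^m_k|^2 .
\]
In each expression, either the first sum is empty or the second runs over all
\(k\). By Step~1 all these numbers are nonpositive. For \(m\ge1\) we get more
precisely
\[
 \Omega_m(\Pi_{\le0}\xi)\le-\E|\Pi_0q_m|^2,\qquad
 \Omega_{-m}(\Pi_{<0}\xi)\le-\E|\Pi_0p_m|^2 .
\]
Apply Lemma~\ref{lem:area} to \(\Pi_{\le0}\xi\) and to \(\Pi_{<0}\xi\). It yields
\begin{equation}\label{eq:zero}
 \sum_{m\ge1}\bigl(|\E p_m|^2+|\E q_m|^2\bigr)\le2\E\|\xi\|^2\le4\|u\|^2 .
\end{equation}

We have \(\E\xi=\varrho\,(Z_0u,u)\), where \(Z_0=\varrho^{-1}\int\wt Z\,d\pi\). This
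deterministic function has finite norm \(N\). So its extension satisfies
\(\int_0^1\sup_s|\nabla U(s+ih)|\,dh<\infty\), and the function is continuous.
Its Fej\'er means converge both uniformly and for \(N\). Hence \(\E p_m\) and
\(\E q_m\) are the Fourier coordinates of \((\E\xi)\circ a\), and \eqref{eq:zero}
reads
\begin{equation}\label{eq:bd}
 \|(Z_0u,u)\circ a\|\le2\|u\|/\varrho .
\end{equation}

\emph{Step 3 (\(Z_0\) is a strict contraction).} Let \(v_1,v_2\) be unit vectors,
\(f=\langle\wt Zv_1,v_2\rangle\) and \(\delta=e^{-4/\varrho}\).
Lemma~\ref{lem:jensen} for \(1-f\) and \(\nu_2\) gives
\(\pi(|1-f|<\delta)\le\varrho/2\). Off this set
\(\operatorname{Re}f\le1-\delta^2/2\), because \(|f|\le1\). Hence
\(\|Z_0\|\le1-\delta^2/4\).

\emph{Step 4 (conclusion).} By Step~3, every \(y\in\cH\) can be written as
\((Z_0u,u)+\overline{(Z_0v,v)}\) with \(\|u\|+\|v\|\le C\delta^{-2}\|y\|\). So
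\eqref{eq:bd} gives
\[
 \|y\circ a\|\le C\varrho^{-1}\delta^{-2}\|y\|
\]
for a dense set of \(y\). Convergence in \(\cH\) implies convergence almost
everywhere along a subsequence, and \(a\) is nonsingular. Fatou's lemma in the
Douglas double integral for the norm therefore extends the bound to all of
\(\cH\). By (F1), \(a\) is quasisymmetric.

Finally, by Lemma~\ref{lem:pair}, \eqref{eq:R} now says that
\(y_k(\wt Z)\circ a\) is \(\omega\)-orthogonal to \(W_Z\). So it lies in \(W_Z\), and
\(y_k(\wt Z)\in W_{a\cdot Z}\) for all \(k\). This means \(\wt Z=a\cdot Z\).
\end{proof}

\section{Overlap bounds the Loewner energy}\label{sec:WP}

We first choose the test matrices. Let \(a\) be quasisymmetric with
\(Z(a)\ne0\), and let \(n\ge1\). By Ky Fan's principle there is an orthogonal
projection \(P\) of rank \(n\) such that \(K=Z(a)P\) satisfies
\begin{equation}\label{eq:K}
 \Theta^2:=\|K\|_2^2=\langle Z(a),K\rangle\ge\tfrac12\sum_{j\le n}s_j^2 .
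\end{equation}
Put \(K_1=\bar VKV^*\). It has rank at most \(n\), its singular values are at
most \(s_j\), and \(\|K_1\|_2\le\Theta\). By \eqref{eq:act},
\[
 \langle a\cdot Z,K\rangle=\Theta^2+\langle Z,K_1\rangle
 -\operatorname{tr}\bigl(K_1^*Z\Gamma Z(1+\Gamma Z)^{-1}\bigr).
\]
Horn's inequality \cite[Chapter~II]{GK} bounds the trace norm of
\(K_1^*Z\Gamma\) by \(\sum_{j\le n}s_j^2\le2\Theta^2\). So for every \(\nu\)
satisfying \eqref{eq:L2},
\begin{equation}\label{eq:aL2}
 \|\langle a\cdot Z,K\rangle\|_{L^2(\nu)}\le C\Theta+\frac{3\Theta^2}{1-r}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
A \(\sigma\)-finite \(\Mob\)-quasi-invariant measure, if nonzero, is equivalent to
a probability \(\mu\), and \(\mu\) is equivalent to \(\mu^\flat\). So it suffices
to prove the quantitative statement on \(\cD\). Put
\(\beta=\mu_1^\flat\wedge a^{-1}\mu_2^\flat\), which has mass at least \(\varrho\).

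First, \(a\) is nonsingular. Otherwise \(a\) or \(a^{-1}\) maps a null set onto a
set of positive measure. Under a rotation-invariant law on \(\cD\) each \(x_i\)
is uniform, so the sequence almost surely avoids a given null set. It almost
surely meets a given set \(B\) of positive measure, because
\(\bigcup_i(B-x_i)\) has full measure for every dense sequence. Hence
\(a\mu_1^\flat\) and \(\mu_2^\flat\) would be singular.

Pass to a subsequence along which \(\pi_n\to\pi\) and the laws of \(Z_n\) under
\(\mu_i^\flat\) converge to \(\nu_i\). By Propositions~\ref{prop:R}
and~\ref{prop:qs} and by \eqref{eq:r}, the map \(a\) is quasisymmetric,
\(r\le r(\varrho)<1\), and \(\wt Z=a\cdot Z\) \(\pi\)-almost everywhere. The
marginals of \(\pi\) are dominated by \(\nu_1,\nu_2\), and both of these satisfy
\eqref{eq:L2}.

Take \(K\) as in \eqref{eq:K} and suppose that \(\Theta>1\). Then
\[
 \varrho\le\nu_1\bigl(|\langle a\cdot Z,K\rangle|<\Theta^{3/2}\bigr)
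 +\nu_2\bigl(|\langle\wt Z,K\rangle|\ge\Theta^{3/2}\bigr)
 \le\frac{C}{(1-r)\log\Theta}+\frac C\Theta .
\]
The first term is estimated by Lemma~\ref{lem:jensen} for
\(F=\Theta^{-2}\langle a\cdot Z,K\rangle\), together with \eqref{eq:aL2}. The
second is estimated by Chebyshev's inequality and \eqref{eq:L2}. So \(\Theta\)
is bounded in terms of \(\varrho\), for every \(n\). By \eqref{eq:K}, the same is
true of \(\sum_js_j^2\). By (F2), \(a\in\WP\) and
\[
 I^L(a)=-12\sum_j\log(1-s_j^2)\le\frac{12}{1-r^2}\sum_js_j^2\le\Phi(\varrho).\qedhere
\]
\end{proof}

\section{Relative entropy dominates the Loewner energy}\label{sec:ent}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The integrand equals \(\Ent(ag\mu|g\mu)\). By joint convexity the left side is
at least \(D=\Ent(a\mu^\flat|\mu^\flat)\), and we may assume \(D<\infty\). The two
measures then have overlap at least \(\frac12e^{-D}\) \cite{BH}. By
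Theorem~\ref{thm:A}, \(I^L(a)\le\Phi(\frac12e^{-D})\). This proves the last
assertion and shows that \(a\in\WP\).

For \(L\ge1\) let \(\beta_L\) be the restriction of \(\mu^\flat\) to the set of \(x\)
at which \(\frac{d(a\mu^\flat)}{d\mu^\flat}(ax)\le L\). Propositions~\ref{prop:R}
and~\ref{prop:qs} apply to \(\beta_L/L\), and \(\beta_L\) increases to \(\mu^\flat\).
So along a subsequence the laws of \(Z_n\) under \(\mu^\flat\) and \(a\mu^\flat\)
converge to \(\nu\) and \(a\cdot\nu\), with \(\nu\) as in Lemma~\ref{lem:nu}. Let
\(H^2=\int(\sqrt{d(a\cdot\nu)}-\sqrt{d\nu})^2\). Data processing and lower
semicontinuity give \(H^2\le\Ent(a\cdot\nu|\nu)\le D\).

The function \(f=\langle\cdot,K\rangle\) has mean \(0\) under \(\nu\). By the
mean-value property it has mean \(\langle Z(a),K\rangle\) under \(a\cdot\nu\).
The Cauchy--Schwarz inequality gives
\[
 |\langle Z(a),K\rangle|\le\sqrt2\,H\bigl(\|f\|_{L^2(\nu)}^2+\|f\|_{L^2(a\cdot\nu)}^2\bigr)^{1/2}.
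\]
Taking \(K\) of rank one gives \(r\le2H\). Suppose \(H\le\frac14\), and take \(K\) as
in \eqref{eq:K}. Then \eqref{eq:L2} and \eqref{eq:aL2} give
\(\Theta^2\le CH(\Theta+\Theta^2)\). If \(H\) is below an absolute constant \(c_0\),
it follows that \(\Theta\le CH\). In that case
\(I^L(a)\le16\sum s_j^2\le CH^2\le CD\). Otherwise \(D\ge c_0^2\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
(i) Necessity on \(X\) is Theorem~\ref{thm:A} with \(\mu_1=\mu_2\), and
\(P_\kappa\) gives sufficiency. From a fully supported measure on the circle,
draw independent points and delete repetitions. This is an equivariant Markov
kernel into \(\cD\), so necessity follows again. For sufficiency use the image
of Lebesgue measure under \(\sigma\sim P_\kappa\).

(ii) For \(\alpha>\frac12\) we have \(C^\alpha\subset H^{1/2}\). The diffeomorphism
with \(\log a'=\mathrm{const}+\sum_j2^{-j/2}\cos(2^j\theta)\) is of class
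\(C^{1+1/2}\) and is not in \(\WP\). It lies in all the other groups listed.

(iii) Right composition commutes with the left action, so the law of
\(\sigma\circ b\) is \(\Mob\)-quasi-invariant. Apply Theorem~\ref{thm:A}.

(iv) The hypothesis makes \(\mu_1=a^{-1}P_\kappa\) quasi-invariant under \(\Mob\),
and \(a\mu_1=P_\kappa\). Apply Theorem~\ref{thm:A} with \(\mu_2=P_\kappa\).
\end{proof}

\section{On the hypotheses and the constants}\label{sec:open}

Propositions~\ref{prop:R} and~\ref{prop:qs} use only rotations. So if
\(\mu_1,\mu_2\) are merely quasi-invariant under rotations and \(a\mu_1\) is not
singular to \(\mu_2\), then \(a\) is quasisymmetric. Three questions remain open.
\begin{itemize}
\item Do rotations alone force \(a\in\WP\)?
\item What is the true growth of \(\Phi\) as \(\varrho\to0\)? Our proof gives only
an iterated exponential bound.
\item What is the best constant in Theorem~\ref{thm:B} at small energy, and how
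close to it is SLE\(_4\), the law of least entropy cost among the \(P_\kappa\)
\cite{CHY}?
\end{itemize}

\appendix
\section{The M\"obius average of a contraction}\label{app:mob}

\begin{proof}[Proof of Lemma~\ref{lem:mob}]
Identify the span of the \(e_k\), \(k\ge1\), with the Bergman space of
holomorphic differentials by differentiation. Then \(K\) is a holomorphic
bidifferential \(K(z_1,z_2)\), and
\(\langle g\cdot Z,K\rangle=\langle Z,g^*K\rangle\), where \(g^*\) is pull-back.
Write \(K=K_++K_-\) with \(K_\pm=\frac12(1\pm z_1)K\). By symmetry it suffices to
treat \(K_-\). In the half-plane coordinate \(z=(\zeta-i)/(\zeta+i)\) we have
\(K_-=i\mathsf MK\), where \(\mathsf M\) is multiplication by \((\zeta_1+i)^{-1}\).

Let \(b(\zeta)=\lambda\zeta+t\), with \(\lambda\in[1,2]\) and \(t\in[0,1]\). We prove
\begin{equation}\label{eq:aff}
 \int_1^2\!\!\int_0^1|\langle Z,b^*K_-\rangle|^2\,dt\,d\lambda\le C\|K\|_2^2
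 \qquad(Z\in\fS).
\end{equation}
This suffices. Indeed, let \(Q'\) be a compact set containing all \(b^{-1}Q\).
By invariance of Haar measure,
\(\int_QF(g)\,dg\le\int_{Q'}F(bg)\,dg\) for \(F\ge0\). Average over \(b\) and
apply \eqref{eq:aff} to \(g\cdot Z\).

With \(\gamma=i-(t+i)/\lambda\), so that \(|\gamma|\le2\), we have
\(b^*K_-=\mathsf M\,(i\lambda^{-1}b^*K+\gamma\,b^*K_-)\). So it is enough to
bound \(\iint|\langle Z_1,b^*K\rangle|^2\,dt\,d\lambda\) by \(C\|K\|_2^2\) for
\(Z_1=\mathsf M^*Z\) and all \(K\) of finite rank.

The formula
\(f(\zeta)=\pi^{-1/2}\int_0^\infty\sqrt\xi\,\hat f(\xi)e^{i\xi\zeta}d\xi\)
identifies the Bergman space with \(L^2(0,\infty)\). There \(\mathsf M\) has kernel
\(-i\sqrt{\xi'/\xi}\,e^{-(\xi-\xi')}\mathbf 1_{\xi>\xi'}\). Hence
\(\|\mathbf 1_{[0,\rho]}Z_1\|_2^2\le\|\mathsf M\mathbf 1_{[0,\rho]}\|_2^2\le\rho/2\).
So \(Z_1\) has a kernel. Put
\[
 \mathsf z(\rho)=\int_0^\rho|Z_1(\xi,\rho-\xi)|^2d\xi,\qquad
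 \mathsf k(\rho)=\int_0^\rho|\hat K(\xi,\rho-\xi)|^2d\xi .
\]
Then \(\int_0^\rho\mathsf z\le\rho/2\) and \(\int_0^\infty\mathsf k=\|K\|_2^2\). By
approximation we may assume that \(\hat K\) has compact support, and then
\[
 \langle Z_1,b^*K\rangle=\int_0^\infty e^{-it\rho}\int_0^\rho
 \lambda Z_1(\lambda\xi,\lambda(\rho-\xi))\,\overline{\hat K(\xi,\rho-\xi)}\,d\xi\,d\rho .
\]
Plancherel's theorem in \(t\) and the Cauchy--Schwarz inequality in \(\xi\) give
\[
 \int_1^2\!\!\int_{\mathbb R}|\langle Z_1,b^*K\rangle|^2dt\,d\lambda
 \le2\pi\int_0^\infty\mathsf k(\rho)\int_1^2\lambda\,\mathsf z(\lambda\rho)\,d\lambda\,d\rho
 \le4\pi\|K\|_2^2 .\qedhere
\]
\end{proof}

\section{The weighted bilinear estimate}\label{app:det}

\begin{proof}[Proof of Lemma~\ref{lem:det}]
For \(j\in\mathbb Z\) let \(\Delta_j\) be the set of pairs with
\(e^j\le\lambda(s,t)<e^{j+1}\). On \(\Delta_j\), \eqref{eq:slope} gives
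\[
 1\le Ce^{-|j|/4}M(s)^{1/4}\wt M(\varphi(t))^{1/4}.
\]
Insert this factor and apply the Cauchy--Schwarz inequality for the measure
\(ds\,d\varphi(t)\). The contribution of \(\Delta_j\) is at most
\(Ce^{-|j|/4}\sqrt{J\wt J}\), where
\[
 J=e^{-j}\iint_{\Delta_j}f^2M^{1/2}G^2\,ds\,d\varphi(t),\qquad
 \wt J=e^{j}\iint_{\Delta_j}\wt f^2\wt M^{1/2}\wt G^2\,ds\,d\varphi(t).
\]
For fixed \(s\), consider the \(t\) with \((s,t)\in\Delta_j\) and \(|t-s|<2^{k+1}\).
Their images lie within \(e^{j+1}2^{k+1}\) of \(\varphi(s)\). Summing over \(k\)
gives \(J\le C\int_\T f^2M^{1/2}\cS_G^2\).

In \(\wt J\), periodicity lets us integrate \(t\) over one period and \(s\) over
\(\mathbb R\). For fixed \(t\), the \(s\) with \((s,t)\in\Delta_j\) and
\(|\varphi(t)-\varphi(s)|<2^{k+1}\) lie within \(e^{-j}2^{k+1}\) of \(t\). So
\(\wt J\le C\int_\T\wt f^2\wt M^{1/2}\cS_{\wt G}^2\). Summing over \(j\) proves
the first claim.

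For the second, apply the sub-mean value inequality to \(|\nabla U|^2\) on the
disc with centre \(w=w(s,t)\) and radius \(\frac12\operatorname{Im}w\). This disc
lies in the cone \(|x-s|\le3h\), at heights comparable to \(|t-s|\). The height
ranges for different \(k\) have bounded overlap, which gives the stated bound.
\end{proof}

\end{document}
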